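\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\Hu}{\mathcal H^{1}}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathscr R}
\newcommand{\YY}{\mathscr Y}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sft}{\mathsf t}
\newcommand{\sfs}{\mathsf s}
\newcommand{\dN}{\partial_N\Omega}
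\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Trc}{\mathrm{Trc}}
\newcommand{\Jmp}{\mathrm{Jmp}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title[Visco-energetic fracture in any dimension]{Visco-energetic solutions for brittle fracture\\ in any dimension and without nucleation costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dal Maso, Rossi, Savar\'e, and Toader constructed visco-energetic solutions of the Francfort--Marigo model in the plane, for cracks with finitely many connected components and with a positive cost for each new component. We remove these three restrictions. For antiplane shear and for linearized elasticity, in any dimension, the viscously corrected scheme converges to a visco-energetic solution with optimal jump transitions. In the plane the cracks remain compact sets of finite length. The main new tool is a substitute for the coarea formula in $GSBD$, which allows jumps to be transferred in any dimension. When the viscous correction is zero, we obtain quasistatic evolutions in three-dimensional linearized elasticity, whose existence was known, to our knowledge, only in dimension two.
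\end{abstract}

\maketitle

\section{Introduction}

In the variational model of \textsc{Francfort} and \textsc{Marigo} \cite{FM}, a crack $\Gamma$ in an elastic body $\Omega\subset\R^n$ grows when the elastic energy it releases pays for its area. The body is loaded by a boundary displacement $g(t)$, and the stored energy is
\[
\E(t,\Gamma)=\min\Big\{\frac12\int_\Omega \C e(u):e(u)\dd x\ :\ u\text{ jumps only on }\Gamma,\ \ u=g(t)\text{ on }\partial_D\Omega\setminus\Gamma\Big\}.
\]
In \emph{linearized elasticity} $u$ is a vector field and $e(u)$ is its symmetrized gradient. In the \emph{antiplane} case $u$ is scalar and the integrand is $|\nabla u|^2$. A \emph{quasistatic evolution} is a map $t\mapsto\Gamma(t)$ with the following properties:
\begin{enumerate}
\item[(I)] $\Gamma(s)\subset\Gamma(t)$ for $s\le t$;
\item[(S)] $\E(t,\Gamma(t))\le\E(t,\Gamma')+\Hn(\Gamma'\setminus\Gamma(t))$ for all $t$ and all $\Gamma'\supset\Gamma(t)$;
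\item[(E)] $\E(t,\Gamma(t))+\Hn(\Gamma(t)\setminus\Gamma(0))=\E(0,\Gamma(0))+\int_0^t\partial_t\E(r,\Gamma(r))\dd r$ for all $t$.
\end{enumerate}

Existence was first proved in the plane, for compact cracks with a bounded number of components \cite{DMT,Ch}. For energies that control the full gradient, the jump transfer lemma of \textsc{Francfort} and \textsc{Larsen} \cite{FL} removed the restrictions on the topology and on the dimension, see also \cite{DMFT}. \textsc{Babadjian} and \textsc{Giacomini} \cite{BG} showed that in the planar antiplane case the resulting cracks are closed. For linearized elasticity with unrestricted cracks, existence is due to \textsc{Friedrich} and \textsc{Solombrino} \cite{FS} when $n=2$. Their proof rests on a planar piecewise Korn inequality \cite{Fr}, and we know of no corresponding existence result for $n\ge3$.

Since (S) is a global condition, quasistatic evolutions may jump too early. The \emph{visco-energetic} (VE) solutions of \textsc{Minotti} and \textsc{Savar\'e} \cite{MS} address this by adding a higher order term to the time incremental scheme. \textsc{Dal Maso}, \textsc{Rossi}, \textsc{Savar\'e}, and \textsc{Toader} \cite{DMRST} applied this idea to planar fracture. Their scheme minimizes
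\begin{equation}\label{old}
\E(t^i,K)+\Hu(K\setminus K^{i-1})+\int_{K\setminus K^{i-1}}\operatorname{dist}(x,K^{i-1})\dd\Hu+(\lambda+\mu)\,\alpha(K^{i-1},K)
\end{equation}
over compact sets $K\supset K^{i-1}$. The integral is modelled on \cite{ATW}, and $\alpha$ counts the components of $K$ that are disjoint from $K^{i-1}$. Their main theorem states that the scheme converges to a VE solution if $\lambda,\mu>0$ and the initial crack has finite length and finitely many components. The nucleation cost $\lambda+\mu$ is essential to their proof, because it bounds the number of components and makes Go\l\c ab's theorem available.

\subsection*{The results}
We delete the last term of \eqref{old}, allow arbitrary rectifiable cracks, and work in any dimension. We also admit the other standard correction, a higher order function of the new area, such as its square. In both the antiplane and the vectorial case we prove the following.
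\begin{itemize}
\item[-] The scheme converges to a VE solution, the areas and the strains converge at every time, and every jump is realized by an optimal transition (\textbf{Theorem \ref{main}}).
\item[-] With no correction, this gives quasistatic evolutions in linearized elasticity for every $n$ (\textbf{Corollary \ref{energetic}}).
\item[-] If $n=2$, the cracks are essentially closed in $\Omega$ and satisfy a uniform density lower bound (\textbf{Theorem \ref{plane}}).
\end{itemize}
We do not prove closedness for $n\ge3$. To our knowledge it is open even for antiplane quasistatic evolutions.

There are two obstacles. First, to transfer a jump one must find, essentially inside an approximating crack, a surface that separates the two sides of the limit crack. For scalar $u$ the coarea formula provides a level set with this property. The symmetrized gradient gives no control on the level sets of $|u|$. Proposition \ref{sep} shows that a suitable modification of one of them is nevertheless a separating surface. The level is selected by a pigeonhole argument on the \emph{traces} of $u$ on the crack.

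Second, without a bound on the components the dissipation is not lower semicontinuous. Completing a finely perforated surface costs only the area of the holes, whereas in the limit the whole surface appears at once. Hence the abstract theorem of \cite{MS} does not apply. We keep its strategy of reparametrizing the discrete solutions, and we prove directly that the scheme loses no area in the limit.

\subsection*{Plan of the paper}
Section \ref{s2} collects the results we quote, and Section \ref{s3} introduces the energy, the dissipation, and the viscous correction. Section \ref{s4} contains the definition of VE solution and the main statements. These are proved in Section \ref{s5} and, for the planar case, in Section \ref{s6}.

\section{Notation and preliminaries}\label{s2}

Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $U$ be an open ball containing $\overline\Omega$. The Neumann boundary $\dN$ is any Borel subset of $\partial\Omega$, and $\partial_D\Omega=\partial\Omega\setminus\dN$. The tensor $\C$ is constant, symmetric, and positive definite on symmetric matrices.

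A set is called \emph{rectifiable} if it is Borel, countably $(\Hn,n-1)$-rectifiable, and of finite $\Hn$ measure. Inclusions involving such sets are understood up to $\Hn$-null sets. A \emph{rigid motion} is an affine map with skew-symmetric gradient. We use freely the density, slicing, and covering theorems in \cite{AFP}. The space $GSBD^2$ consists of the functions $u\in GSBD$ (see \cite{DM}) with $e(u)\in L^2$ and $\Hn(J_u)<\infty$.

\begin{theorem}[{\cite[Thm.~1.1]{CC21}}]\label{cpt}
Let $u_k\in GSBD^2(U)$, with $\|e(u_k)\|_{L^2}+\Hn(J_{u_k})$ bounded. Along a subsequence, the set $A_\infty=\{|u_k|\to\infty\}$ has finite perimeter, and there is $u\in GSBD^2(U)$, with $u=0$ on $A_\infty$, such that $u_k\to u$ a.e.\ and $e(u_k)\rightharpoonup e(u)$ in $L^2$ on $U\setminus A_\infty$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.1]{CC19}}]\label{dens}
Let $B$ be a ball and $u\in GSBD^2(B)$. There are $u_j\in SBV^2(B;\R^n)\cap L^\infty$, with $J_{u_j}$ closed in $B$ and $u_j\in W^{1,\infty}(B\setminus J_{u_j};\R^n)$, such that $u_j\to u$ in measure, $e(u_j)\to e(u)$ in $L^2$, and $\Hn(J_{u_j}\triangle J_u)\to0$.
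\end{theorem}

\begin{theorem}[\cite{CCS}]\label{korn}
Let $O$ be a bounded Lipschitz domain and $u\in GSBD^2(O)$. There are a set $\omega\subset O$ of finite perimeter and $z\in H^1(O;\R^n)$ such that $u=z$ on $O\setminus\omega$ and
\[
\Hn(\partial^*\omega)\le c\,\Hn(J_u),\qquad |\omega|\le c\,\Hn(J_u)^{\frac n{n-1}},\qquad \|e(z)\|_{L^2}\le c\,\|e(u)\|_{L^2}.
\]
The constant $c$ depends only on $O$ and is invariant under dilations.
\end{theorem}

\begin{theorem}[{\cite[Thm.~2.3]{FLS}}]\label{ahl}
Let $O$ be open, $M\ge1$, and $u\in GSBD^2(O)$. Suppose that
\begin{equation}\label{qm}
\frac12\int_B\C e(u):e(u)\dd x+\Hn(J_u\cap B)\le\frac12\int_B\C e(v):e(v)\dd x+M\Hn(J_v\cap B)
\end{equation}
for all balls $B\Subset O$ and all $v\in GSBD^2(O)$ with $\{v\ne u\}\Subset B$. Then $\Hn(J_u\cap B_r(x))\ge c\,r^{n-1}$ whenever $x\in\overline{J_u}$ and $B_r(x)\subset O$, where $c=c(n,\C,M)>0$.
\end{theorem}

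\subsection*{The antiplane case}
We write everything for linearized elasticity. For the antiplane case, read $\nabla u$ for $e(u)$, the identity for $\C$, and the scalar space $GSBV^2$ for $GSBD^2$. Theorem \ref{cpt} then follows from Ambrosio's theorem applied to truncations, as explained in the introduction of \cite{CC21}. For $u\in SBV$, the scalar version of Theorem \ref{ahl} is due to \cite{BL}. Theorems \ref{dens} and \ref{korn} enter only in two arguments, which become elementary for scalar functions, as we indicate there.

\section{Setup for visco-energetic solutions}\label{s3}

\subsection*{The state space}
A \emph{crack} is a rectifiable subset of $\overline\Omega\setminus\dN$, defined up to null sets. A \emph{state} is a pair $X=(K,\Gamma)$, where $\Gamma$ is a crack and $K\subset\overline\Omega$ is a compact set containing it. The energy and the dissipation depend only on $\Gamma$. The set $K$ serves to measure the distance from the crack. We denote by $\X$ the set of states, and write $X\preceq X'$ if $K\subset K'$ and $\Gamma\subset\Gamma'$.

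Let $d_K=\operatorname{dist}(\cdot,K)$, with $d_\emptyset=\operatorname{diam}\Omega$. The Hausdorff distance is $\sfh(K,K')=\max_{\overline\Omega}|d_K-d_{K'}|$, and we metrize $\X$ by
\[
\varrho(X,X')=\sfh(K,K')+\Hn(\Gamma\triangle\Gamma').
\]
An increasing curve $X\colon[0,T]\to\X$ has one-sided limits $X(t\pm)$, where $X(0-):=X(0)$ and $X(T+):=X(T)$. Its jump set $\mathrm J_X=\{t:X(t-)\ne X(t+)\}$ is at most countable.

\subsection*{The energy functional}
We fix $g\in C^1([0,T];H^1(\Omega;\R^n))$ and extend it to $U$ by a linear extension operator. Set
\[
\V(g(t),\Gamma)=\{u\in GSBD^2(U):\ u=g(t)\text{ in }U\setminus\Omega,\ \ J_u\subset\Gamma\cup\dN\}.
\]
We use the scalar product $\langle\xi,\xi'\rangle=\int_\Omega\C\xi:\xi'\dd x$ and its norm $\|\cdot\|$, and define
\[
\E(t,X)=\E(t,\Gamma)=\inf\{\tfrac12\|e(u)\|^2:\ u\in\V(g(t),\Gamma)\}.
\]
Let $G(t)=e(g(t))$, and let $P_\Gamma$ be the orthogonal projection onto the closure of the linear space $\{e(w):w\in\V(0,\Gamma)\}$, which increases with $\Gamma$. The equilibrium strain is $\sfe(t,\Gamma)=(I-P_\Gamma)G(t)$, and
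\begin{equation}\label{power}
\E(t,\Gamma)=\tfrac12\|\sfe(t,\Gamma)\|^2,\qquad \partial_t\E(t,\Gamma)=\langle\sfe(t,\Gamma),\dot G(t)\rangle .
\end{equation}
In particular $\E$ and $\partial_t\E$ are uniformly bounded.

\subsection*{The dissipation and the viscous correction}
We fix $\kappa\ge0$ and a nondecreasing, locally Lipschitz function $\psi\colon[0,\infty)\to[0,\infty)$ with $\psi(\ell)=o(\ell)$ as $\ell\downarrow0$. For $X\preceq X'$ we set
\begin{gather*}
\sfd(X,X')=\Hn(\Gamma'\setminus\Gamma),\qquad \Delta(X,X')=\int_{\Gamma'\setminus\Gamma}d_K\dd\Hn=\int_{\Gamma'}d_K\dd\Hn,\\
\delta=\psi(\sfd)+\kappa\Delta,\qquad \sfD=\sfd+\delta .
\end{gather*}
The choice $\psi=0$, $\kappa=1$ corresponds to \eqref{old} with $\lambda=\mu=0$. The choice $\psi(\ell)=c\ell^2$, $\kappa=0$ is the model case of \cite{MS}; when $\kappa=0$ one may take $K\equiv\overline\Omega$ and forget it. Since $d_K\le\sfh(K,K')$ on $K'$, the correction is of higher order:
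\begin{equation}\label{higher}
\delta(X,X')\le\varpi(\varrho(X,X'))\,\sfd(X,X'),\qquad \varpi(r):=\kappa r+\sup_{0<\ell\le r}\frac{\psi(\ell)}\ell\xrightarrow[r\downarrow0]{}0 .
\end{equation}

\section{VE solutions: definition and main results}\label{s4}

\subsection{Definition of VE solution}
The following notions are those of \cite{MS,DMRST}, without the nucleation terms. Let
\[
\YY(t,X)=\inf_{X'\succeq X}\big(\E(t,X')+\sfD(X,X')\big),\qquad \RR(t,X)=\E(t,X)-\YY(t,X)\ge0,
\]
and let $M(t,X)$ be the set of minimizers. We call $X$ \emph{stable} at time $t$ if $\RR(t,X)=0$.

A \emph{transition} from $X_-$ to $X_+$ is an increasing continuous map $\vartheta\colon S\to\X$ on a compact set $S\subset\R$, with $\vartheta(\min S)=X_-$ and $\vartheta(\max S)=X_+$. The \emph{gaps} of $S$ are the bounded components $I=(I^-,I^+)$ of $\R\setminus S$. The cost of $\vartheta$ at time $t$ is
\[
\Trc(t,\vartheta,S)=\sum_{I\text{ gap}}\delta(\vartheta(I^-),\vartheta(I^+))+\sum_{s\in S\setminus\{\max S\}}\RR(t,\vartheta(s)),
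\]
and $\sfc(t,X_-,X_+)$ is the infimum of this cost over all transitions. For an increasing curve we put
\[
\Jmp_\sfc(X;[0,t])=\sum_{r\in[0,t)}\sfc(r,X(r),X(r+))+\sum_{r\in(0,t]}\sfc(r,X(r-),X(r)).
\]

\begin{definition}\label{defVE}
An increasing curve $X\colon[0,T]\to\X$ is a \emph{VE solution} if $X(t)$ is stable at time $t$ for every $t\notin\mathrm J_X$, and if for every $t\in[0,T]$
\begin{multline}\label{EB}
\E(t,X(t))+\Hn(\Gamma(t)\setminus\Gamma(0))+\Jmp_\sfc(X;[0,t])\\=\E(0,X(0))+\int_0^t\partial_t\E(r,X(r))\dd r .
\end{multline}
\end{definition}

\subsection{Existence and properties of VE solutions}
Given $X_0=(K_0,\Gamma_0)\in\X$ and a partition $0=t^0<t^1<\dots<t^{N}=T$, we set $X^0=X_0$ and choose
\begin{equation}\label{scheme}
X^i=(K^i,\Gamma^i)\in M(t^i,X^{i-1}),\qquad K^i=K^{i-1}\cup\operatorname{spt}(\Hn\res\Gamma^i).
\end{equation}
This is possible by Corollary \ref{exist} below, because the minimized functional does not depend on $K^i$. The \emph{discrete solution} equals $X_0$ at $t=0$ and $X^i$ on $(t^{i-1},t^i]$.

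\begin{theorem}[Existence and convergence]\label{main}
Let $n\ge2$ and $X_0\in\X$. Let $X_k=(K_k,\Gamma_k)$ be discrete solutions whose time steps tend to $0$. Then there are a subsequence and a VE solution $X=(K,\Gamma)$, with $X(0)=X_0$, such that the following hold.
\begin{enumerate}[\rm(a)]
\item For every $t\in[0,T]$ we have $\sfh(K_k(t),K(t))\to0$ and
\[
\Hn\res\Gamma_k(t)\overset*\rightharpoonup\Hn\res\Gamma(t),\qquad \sfe(t,\Gamma_k(t))\to\sfe(t,\Gamma(t))\ \text{ in }L^2 .
\]
\item For every $t\in\mathrm J_X$ there is a transition $\vartheta$ from $X(t-)$ to $X(t+)$, passing through $X(t)$, whose cost equals
\[
\sfc(t,X(t-),X(t+))=\E(t,X(t-))-\E(t,X(t+))-\sfd(X(t-),X(t+)).
\]
The state $\vartheta(s)$ is stable at time $t$ for every non-isolated $s$, and $\vartheta(I^+)\in M(t,\vartheta(I^-))$ for every gap $I$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Quasistatic evolutions]\label{energetic}
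Let $n\ge2$, and let the crack $\Gamma_0$ satisfy {\rm(S)} at $t=0$. Then there is an evolution in linearized elasticity with $\Gamma(0)=\Gamma_0$ that satisfies {\rm(I)}, {\rm(S)}, and {\rm(E)}.
\end{corollary}

\begin{theorem}[Compact cracks in the plane]\label{plane}
Let $n=2$, and let $(K,\Gamma)$ be any state of the solution, or of the transitions, constructed in Theorem \ref{main}. There is $c>0$, depending only on $\Omega,\C,g,\psi,\kappa$, such that
\begin{equation}\label{ldb}
\Hu(\Gamma\cap B_r(x))\ge c\,r\qquad\text{whenever }x\in K\text{ and }B_r(x)\subset\Omega\setminus K_0 .
\end{equation}
If $K_0$ is rectifiable and $\Gamma_0=K_0\setminus\dN$, then the compact set $K$ has finite length and $\Hu\big((K\setminus\Gamma)\cap\Omega\big)=0$.
\end{theorem}

Every initial crack admitted in \cite{DMRST} is compact and rectifiable, so the last statement applies to it.

\begin{remark}
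If $\psi=0$, Definition \ref{defVE} alone is not very restrictive, because points can be added to $K$ at no cost. For instance, a quasistatic evolution paired with $K(t)=\overline\Omega$ for $t>0$ satisfies it. In this case the substance lies in the convergence of the scheme \eqref{scheme}, which never adds such points, and in Theorem \ref{plane}, which excludes them from $\Omega$ in the limit when $n=2$. For $n\ge3$ we do not exclude that $K(t)$ is larger than $K_0\cup\operatorname{spt}(\Hn\res\Gamma(t))$. This has no effect if $\kappa=0$.
\end{remark}

\section{Proofs of the main results}\label{s5}

\subsection{A substitute for the coarea formula}
In this subsection $c,C$ depend only on $n$, and $C_\theta$ also depends on a parameter $\theta$.

\begin{proposition}\label{sep}
For all $\eta,\Lambda>0$ there is $\sigma=\sigma(n,\eta,\Lambda)\in(0,\frac12)$ with the following property. If $u\in GSBD^2(B_1)$, $\Hn(J_u)\le\Lambda$, and $\|e(u)\|_{L^2}\le\sigma$, then there is a set $A\subset B_1$ of finite perimeter such that
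\[
\Hn\big((\partial^*A\cap B_1)\setminus J_u\big)\le\eta,\qquad \big|\{|u|\le\sigma\}\setminus A\big|+\big|A\cap\{|u|\ge1\}\big|\le\eta .
\]
\end{proposition}

For scalar $u$, the coarea formula shows that $A=\{|u|<\zeta\}$ works for some $\zeta\in(\frac12,1)$. For vector fields we need two elementary facts. First, for every nonzero affine map $a$, every ball $B$, and every $t>0$,
\begin{equation}\label{affine}
\big|\{y\in B:|a(y)|\le t\,\textstyle\sup_B|a|\}\big|\le Ct|B| .
\end{equation}
Second, if $B$ has radius $r$, Fubini's theorem gives
\begin{equation}\label{segments}
\frac1{|B|^2}\int_B\int_B\Big(\int_{[y,z]}|f|\dd\Hu\Big)\dd y\dd z\le Cr^{1-n}\int_B|f|\dd x .
\end{equation}

Given a closed set $J$, we call a pair $(y,z)$ \emph{blocked} if the segment $[y,z]$ meets $J$. The next lemma is a variant of the Korn--Poincar\'e inequality of \cite{CCF}, and it is proved by the same method. It involves only the blocked pairs, so it ignores parts of $J$ that are hidden behind others.

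\begin{lemma}\label{visible}
Let $B$ be a ball of radius $r$, and let $u$ be locally Lipschitz outside a closed null set $J$. Suppose that the blocked pairs form a fraction at most $\eps\le c$ of $B\times B$. Then there is a rigid motion $a$ such that $|u-a|\le C\eps^{-1}r^{1-n}\int_B|e(u)|\dd x$ outside a subset of $B$ of measure at most $C\eps|B|$.
\end{lemma}

\begin{proof}
Let $\Theta=C\eps^{-1}r^{1-n}\int_B|e(u)|\dd x$. Call a pair \emph{good} if $|(u(y)-u(z))\cdot(y-z)|\le 2r\Theta$. Almost every unblocked pair with $\int_{[y,z]}|e(u)|\le\Theta$ is good, by integration along the segment. By \eqref{segments}, the good pairs form a fraction at least $1-2\eps$.

Pick $z_0,\dots,z_n$ at random in fixed small balls around the vertices of a regular simplex in $B$ of size comparable to $r$. If $\eps$ is small, there is a choice for which all pairs $(z_i,z_j)$ are good, and all pairs $(y,z_i)$ are good for $y$ outside a set of measure $C\eps|B|$. The affine map that interpolates $u$ at the points $z_i$ then has symmetrized gradient at most $C\Theta/r$. So some rigid motion $a$ satisfies $|u(z_i)-a(z_i)|\le C\Theta$ for all $i$.

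For non-exceptional $y$ we get $|(u(y)-a(y))\cdot(y-z_i)|\le Cr\Theta$ for all $i$, because $(a(y)-a(z_i))\cdot(y-z_i)=0$. By subtraction the same bound holds with $z_i-z_0$ in place of $y-z_i$. Hence $|u(y)-a(y)|\le C\Theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
By Theorem \ref{dens} we may assume that $u$ is a bounded $SBV$ function, locally Lipschitz outside the relatively closed set $J_u$, with $\Hn(J_u)\le\Lambda+1$ and $\|e(u)\|_{L^2}\le2\sigma$. For such $u$ it suffices to find a level $\zeta\in[2\sigma,\frac12)$ and a set $A\subset\{|u|\le\zeta\}$ for which $\Hn((\partial^*A\cap B_1)\setminus J_u)$ and $|B_1\cap\{|u|\le\zeta\}\setminus A|$ are at most $\eta/4$.

Extend $u$ by zero to $\R^n$, and let $J=J_u\cup\partial B_1$, a compact set. We will choose first a small $\theta$, then a large integer $N$, and finally a small $\sigma$. Put $L=C\theta^{-2}$, with $C$ large.

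\step{Step 1: choice of the level.}
For $\zeta>0$ let $I_\zeta=[\zeta/L,L\zeta]$. Denoting by $u^\pm$ the traces of $u$ on $J$, let $\mathfrak n_\zeta$ be the measure whose density with respect to $\Hn\res J$ is
\[
\Hn\big(\{\xi\in\mathbb S^{n-1}:\ |u^+\cdot\xi|\in I_\zeta\ \text{ or }\ |u^-\cdot\xi|\in I_\zeta\}\big).
\]
The intervals $I_\zeta$ with $\zeta=L^{-3},L^{-6},\dots,L^{-3N}$ are disjoint. We can therefore fix one of these levels so that
\begin{equation}\label{pigeon}
\mathfrak n_\zeta(\R^n)\le C\,\Hn(J)/N .
\end{equation}
We take $\sigma$ so small that all terms $C_\theta\sqrt\sigma$ below are less than $L^{-3N-1}$, and hence less than $\zeta/L$. Define
\[
W=\{|u|\le\zeta\},\qquad \varphi(x,r)=\frac{|W\cap B_r(x)|}{|B_r|},\qquad W_\theta=\{x:\ \varphi(x,r)\ge\theta\ \text{ for all }r>0\}.
\]
The set $W_\theta$ is closed, contains $\R^n\setminus B_1$, and satisfies $W_\theta\setminus J\subset W$. A ball with $\varphi\le\theta$ has at least half of its volume in $B_1$, so its radius is at most $2$. Each point of $W\setminus W_\theta$ is thus the centre of a ball $B$ with $|W\cap B|\le2\theta|B\cap B_1|$. By the Besicovitch covering theorem,
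\begin{equation}\label{lost}
|W\setminus W_\theta|\le C\theta .
\end{equation}
Let $Z=\partial W_\theta\setminus J\subset B_1$, and introduce the measure
\[
\mathfrak m=C\theta^{1/n}\,\Hn\res J+C_\theta\,\mathfrak n_\zeta+C\sigma^{-1}|e(u)|^2\dd x .
\]
In Steps 2--4 we prove the following.

\smallskip\noindent\textbf{Claim.} \emph{For every $x\in Z$ there is $r\in(0,2]$ such that $r^{-1}|W\cap B_{2r}(x)|\le\mathfrak m(B_r(x))$.}

\step{Step 2: a first rigid motion.}
Fix $x\in Z$; in Steps 2--4 all balls are centred at $x$. The Claim is clear if $\int_{B_r}|e(u)|^2\dd x\ge\sigma r^{n-1}$ for some $r\le2$. So we may assume that
\begin{equation}\label{strain}
r^{1-n}\int_{B_r}|e(u)|\dd x\le Cr^{1-n/2}\|e(u)\|_{L^2(B_r)}\le C\sqrt{\sigma r}\qquad\text{for all }r\le2 .
\end{equation}
We say that a rigid motion $a$ \emph{fits at scale $r$} if $|u-a|\le C_\theta\sqrt{\sigma r}$ outside an exceptional subset of $B_r$ of measure at most $\frac\theta2|B_r|$. We show that either the Claim holds, or there are $r_1\le1$ and $a_1$ such that
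\begin{equation}\label{start}
a_1\text{ fits at scale }r_1,\qquad \sup\nolimits_{B_{r_1}}|a_1|\ge\tfrac34\zeta .
\end{equation}

We have $|u(x)|\le\zeta$. If $|u(x)|=\zeta$, take $a_1\equiv u(x)$ and $r_1$ small; this works because $u$ is Lipschitz near $x$.

If $|u(x)|<\zeta$, then $W$ contains a neighbourhood of $x$. Since $x\in\partial W_\theta$, there are $x_j\to x$ and radii $\rho_j\le2$ with $\varphi(x_j,\rho_j)<\theta$, and the $\rho_j$ stay away from $0$. As $x\in W_\theta$, it follows that $\varphi(x,2r_1)=\theta$ for some $r_1\le1$. There are two cases.

If $\Hn(J\cap B_{r_1})\ge c\,\theta^{1-1/n}r_1^{n-1}$, then
\[
r_1^{-1}|W\cap B_{2r_1}|=C\theta r_1^{n-1}\le C\theta^{1/n}\Hn(J\cap B_{r_1}),
\]
and the Claim holds. Otherwise, if $c$ is small, Theorem \ref{korn} in $B_{r_1}$ gives $|\omega|\le\frac\theta4|B_{r_1}|$. The classical Korn--Poincar\'e inequality for $z$, Chebyshev's inequality, and \eqref{strain} then provide a rigid motion $a_1$ that fits at scale $r_1$. Since $\varphi(x,r_1)\le2^n\theta$, we have $|u|>\zeta$ at some non-exceptional point. This proves \eqref{start}.

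\step{Step 3: enlarging the ball until the crack is visible.}
Let $\beta(r)$ be the fraction of blocked pairs in $B_r\times B_r$, a continuous function of $r$. Let $\eps=c\theta$, with $c$ so small that the exceptional set in Lemma \ref{visible} has fraction at most $\theta/2$. Let $R$ be the smallest $r\in[r_1,2]$ with $\beta(r)\ge\eps$, and $R=2$ if there is none. By Lemma \ref{visible} and \eqref{strain}, some rigid motion fits at each scale $r\in(r_1,R]$.

Two motions that fit at scales $r\le r'\le2r$ differ by at most $C_\theta\sqrt{\sigma r}$ on half of $B_r$. By \eqref{affine} the same holds on all of $B_r$, with a larger constant. Summing over dyadic scales, we obtain a motion $a$ that fits at scale $R$ and satisfies $\sup_{B_{r_1}}|a-a_1|\le C_\theta\sqrt\sigma$. Moreover $\varphi(x,R)\ge\theta$, so $|a|\le2\zeta$ on a fraction $\theta/2$ of $B_R$. By \eqref{start} and \eqref{affine},
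\begin{equation}\label{size}
\zeta/2\le\sup\nolimits_{B_R}|a|\le C\zeta/\theta .
\end{equation}
If we had $\beta(R)<\eps$, then $R=2$ and $u$ would vanish on three quarters of $B_R$. This would give $\sup_{B_R}|a|\le C_\theta\sqrt\sigma$, contrary to \eqref{size}. Hence $\beta(R)\ge\eps$.

\step{Step 4: the visible traces lie in $I_\zeta$.}
The pairs with both points exceptional for $a$ form a fraction at most $\theta^2/4\le\eps/2$ of $B_R\times B_R$. By symmetry, a fraction at least $\eps/4$ of the pairs $(y,z)$ are blocked and have $|u(y)-a(y)|\le C_\theta\sqrt\sigma$.

Write $\xi=(z-y)/|z-y|$. For fixed $y$ with $a(y)\neq0$, the points $z$ with $|a(y)\cdot\xi|\le t|a(y)|$ lie in a slab of width $4tR$. Together with \eqref{affine} and \eqref{size}, this shows that $|a(y)\cdot\xi|\ge t^2\zeta/2$ outside a fraction $Ct$ of the pairs. We choose $t$ so that $Ct=\eps/16$. By \eqref{segments} and \eqref{strain}, we also have $\int_{[y,z]}|e(u)|\le C_\theta\sqrt\sigma$ outside a fraction $\eps/16$.

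A fraction at least $\eps/8$ of the pairs has all these properties. For almost every such pair, let $w$ be the first point of $J$ on the segment from $y$ to $z$. The limit of $u\cdot\xi$ at $w$ along $[y,w)$ differs from $a(y)\cdot\xi$ by at most $C_\theta\sqrt\sigma$. Since $c\theta^2\zeta\le|a(y)\cdot\xi|\le C\zeta/\theta$, the modulus of this limit lies in $I_\zeta$. By slicing \cite[Thm.~3.108]{AFP}, the limit equals $u^+(w)\cdot\xi$ or $u^-(w)\cdot\xi$ for almost every line.

Give the oriented lines $p+\R\xi$, with $p\in\xi^\perp$, the measure $\mathrm d\Hn(p)\dd\Hn(\xi)$. By the area formula, the lines containing such a point $w\in J\cap B_R$ have measure at most $\mathfrak n_\zeta(B_R)$. In polar coordinates, the pairs that span a set of lines of measure $m$ form a fraction at most $CR^{1-n}m$ of $B_R\times B_R$. Thus $\eps/8\le CR^{1-n}\mathfrak n_\zeta(B_R)$, and the Claim holds with $r=R$.

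\step{Step 5: conclusion.}
By the Besicovitch theorem, $Z$ is covered by countably many closed balls $\overline B_{r_i}(x_i)$, as in the Claim, with bounded overlap. Choose $\rho_i\in(r_i,2r_i)$ such that $\Hn(W\cap\partial B_{\rho_i}(x_i))\le\mathfrak m(B_{r_i}(x_i))$, and set
\[
A=(W_\theta\cap B_1)\setminus\bigcup\nolimits_iB_{\rho_i}(x_i).
\]
Let $O\Subset B_1\setminus J$ be open. For large $m$, the first $m$ open balls cover the compact set $Z\cap\overline O$. The boundary of $W_\theta\setminus\bigcup_{i\le m}B_{\rho_i}(x_i)$ in $O$ is then contained in $\bigcup_i W\cap\partial B_{\rho_i}(x_i)$. By lower semicontinuity, the perimeter of $A$ in $B_1\setminus J$ is at most $C\mathfrak m(\R^n)$. Since $J$ is compact and $\Hn(J)<\infty$, the set $A$ has finite perimeter.

Up to a null set $A\subset W$, and \eqref{lost} and the Claim give $|(W\cap B_1)\setminus A|\le C\theta+C\mathfrak m(\R^n)$. Finally, by \eqref{pigeon},
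\[
\mathfrak m(\R^n)\le\big(C\theta^{1/n}+C_\theta/N\big)\Hn(J)+C\sigma .
\]
This is as small as we wish if $\theta$, $N$, and $\sigma$ are chosen in this order.
\end{proof}

\subsection{Lower semicontinuity and mutual recovery sequences}
For $\Sigma\subset\overline\Omega$, a unit vector $\nu$, and $B_r^+=\{y\in B_r(x):(y-x)\cdot\nu>0\}$, set
\[
\gamma(\Sigma;x,\nu,r)=\inf_A\Big\{r^{1-n}\Hn\big((\partial^*A\cap B_r(x))\setminus\Sigma\big)+r^{-n}|A\triangle B_r^+|\Big\},
\]
where $A\subset B_r(x)$ ranges over sets of finite perimeter. This quantity is even in $\nu$. The next notion is a one-sided version of the $\sigma$-convergence of \cite{GP}.

\begin{definition}
Let $\Sigma_k,\Sigma\subset\overline\Omega$ be rectifiable, with $\sup_k\Hn(\Sigma_k)<\infty$. We say that $(\Sigma_k)$ \emph{cuts} $\Sigma$ if
\[
\lim_{r\downarrow0}\limsup_{k\to\infty}\gamma(\Sigma_k;x,\nu_\Sigma(x),r)=0\qquad\text{for $\Hn$-a.e.\ }x\in\Sigma .
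\]
For cracks, we write $\Gamma_k\rightsquigarrow\Gamma$ if $(\Gamma_k\cup\dN)$ cuts $\Gamma\cup\dN$.
\end{definition}

This property is preserved if we pass to a subsequence, enlarge the $\Sigma_k$, or change them on sets of vanishing measure. A constant sequence $(\Sigma)$ cuts $\Sigma$, because at almost every point $\Sigma$ agrees with a $C^1$ hypersurface up to a set of density zero.

\begin{lemma}\label{lsc}
If $\Gamma_k\rightsquigarrow\Gamma$, then $\int_\Gamma\phi\dd\Hn\le\liminf_k\int_{\Gamma_k}\phi\dd\Hn$ for every continuous $\phi\ge0$. If $\Gamma_k\rightsquigarrow\Gamma^{(j)}$ for all $j\in\mathbb N$, then $\bigcup_j\Gamma^{(j)}$ is a crack and $\Gamma_k\rightsquigarrow\bigcup_j\Gamma^{(j)}$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be a weak$^*$ limit point of $\Hn\res(\Gamma_k\cup\dN)$. By lower semicontinuity, a set that is $L^1$-close to half of the unit ball has perimeter at least $\omega_{n-1}-o(1)$ in that ball. Hence $\mathfrak m(\overline B_r(x))\ge(\omega_{n-1}-o(1))r^{n-1}$ for a.e.\ $x\in\Gamma\cup\dN$. It follows that $\mathfrak m\ge\Hn\res(\Gamma\cup\dN)$, and subtracting the integral over $\dN$ gives the inequality.

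The normals of two rectifiable sets agree a.e.\ on their intersection, so unions of cut sets are cut. The inequality bounds the measure of finite unions, and hence that of the countable union.
\end{proof}

\begin{proposition}\label{jumpcut}
Let $\Gamma_k$ be cracks of bounded measure, and let $u_k\in\V(g(t),\Gamma_k)$ have bounded $\|e(u_k)\|$. Then there are a subsequence, a crack $\Gamma$, and $u\in\V(g(t),\Gamma)$ such that
\[
\Gamma_k\rightsquigarrow\Gamma,\qquad \|e(u)\|\le\liminf\nolimits_k\|e(u_k)\| .
\]
If $\|e(u_k)\|\to\|e(u)\|$, then $e(u_k)\to e(u)$ in $L^2$.
\end{proposition}

\begin{proof}
Take $u$ and $A_\infty$ from Theorem \ref{cpt}, and let $\Gamma=J_u\setminus\dN$. Since $e(u)=0$ on $A_\infty$, we have $\langle e(u_k),e(u)\rangle\to\|e(u)\|^2$. This gives both statements on the strains. It remains to show that $(J_{u_k})$ cuts $J_u$.

We may assume that $\Hn\res J_{u_k}+|e(u_k)|^2\dd x$ converges weakly$^*$. The limit has finite upper $(n-1)$-density $\Hn$-a.e. So for a.e.\ $x\in J_u$ there is $\Lambda$ such that, for small $r$ and then large $k$,
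\[
\Hn(J_{u_k}\cap B_r(x))+\int_{B_r(x)}|e(u_k)|^2\dd y\le\Lambda r^{n-1}.
\]
The set $A_\infty$ has finite perimeter, and it cannot have density $1$ at a point of $J_u$. For a.e.\ $x\in J_u$ we can thus orient $\nu_u(x)$ so that $A_\infty$ has density $0$ on the positive side. Set
\[
w_k(y)=\frac{2\,(u_k(x+ry)-u^+(x))}{|u^+(x)-u^-(x)|},\qquad y\in B_1 .
\]
Then $\Hn(J_{w_k})\le\Lambda$ and $\|e(w_k)\|_{L^2}^2\le C(x)\,r$.

Given $\eta>0$, let $\sigma$ be as in Proposition \ref{sep}. At almost every point, $u_k$ tends to $u$ or to infinity. Therefore $|w_k|\le\sigma$ on $B_1^+$ and $|w_k|\ge1$ on $B_1\setminus B_1^+$, except on a set whose measure vanishes as $k\to\infty$ and then $r\to0$. Proposition \ref{sep} yields $\limsup_{r}\limsup_k\gamma(J_{u_k};x,\nu_u(x),r)\le2\eta$.
\end{proof}

\begin{corollary}\label{exist}
The infima defining $\E(t,\Gamma)$ and $\YY(t,X)$ are attained.
\end{corollary}

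\begin{proof}
Apply Proposition \ref{jumpcut} to a minimizing sequence of displacements, and let $\Gamma'=\Gamma\cup(J_u\setminus\dN)$. For $\E$ the sequence of cracks is constant. Lemma \ref{lsc} then gives $\Hn(\Gamma')\le\Hn(\Gamma)$, so $u$ is admissible. For $\YY$ the minimizing cracks contain $\Gamma$ and cut $\Gamma'$. Lemma \ref{lsc}, with $\phi=1$ and $\phi=d_K$, shows that $(\overline\Omega,\Gamma')$ is a minimizer.
\end{proof}

Once separating sets are available, jumps can be transferred by the reflection argument of \cite{FL}.

\begin{proposition}[Transfer of jumps]\label{transfer}
Suppose that $(\Sigma_k)$ cuts $\Sigma$. Let $v\in GSBD^2(U)$ vanish outside $\Omega$, and let $\eta>0$. Then there are $v_k\in GSBD^2(U)$, vanishing outside $\Omega$, such that
\[
\limsup_k\|e(v_k)-e(v)\|\le\eta,\qquad \limsup_k\Hn\big(J_{v_k}\setminus(\Sigma_k\cup(J_v\setminus\Sigma))\big)\le\eta .
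\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $v\in SBV^2\cap L^\infty$.} In the scalar case it suffices to truncate. In the vectorial case, let $\tilde v_j$ approximate $v$ as in Theorem \ref{dens}. Apply Theorem \ref{korn} to $\tilde v_j$ in each of the finitely many components of $O=U\setminus\overline\Omega$. We obtain $z_j\in H^1(O;\R^n)$, equal to $\tilde v_j$ outside a set $\omega_j$, with $\Hn(\partial^*\omega_j)\to0$. Moreover $e(z_j)\to0$ in $L^2$ and $z_j\to0$ in measure, so $z_j\to0$ in $H^1(O)$ by Korn's inequality.

Extend $z_j$ so that $z_j\to0$ in $H^1(U)$. The function $(\tilde v_j-z_j)1_\Omega$ belongs to $SBV^2$, and its strain tends to $e(v)$. Its jump set lies in $J_{\tilde v_j}\cup\partial^*\omega_j$, because the trace of $\tilde v_j-z_j$ vanishes on the rest of $\partial\Omega$. Truncating its components completes the reduction.

\smallskip\noindent\emph{Step 2: local construction.} Let $\Sigma'=J_v\cap\Sigma$. Through a.e.\ $x\in\Sigma'$ there is a Lipschitz graph $\mathcal M$, with normal $\nu_\Sigma(x)$ and density $1$ at $x$, such that
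\[
\Hn\big((J_v\setminus \mathcal M)\cap B_r(x)\big)+\int_{B_r(x)}|\nabla v|^2\dd y=o(r^{n-1}).
\]
If $x\in\Omega$ we take $\mathcal M$ of class $C^1$, and $r$ so small that $B_r=B_r(x)\subset\Omega$. If $x\in\partial\Omega$ we take $\mathcal M=\partial\Omega$. Let $\mathcal M^\pm$ be the two sides of $\mathcal M$, with $\mathcal M^+=\Omega$ in the latter case. Reflection across the graph gives bounded functions $v_\pm\in SBV^2(B_r;\R^n)$ with
\[
v_\pm=v\ \text{ on }\mathcal M^\pm\cap B_r,\qquad \Hn(J_{v_\pm})+\int_{B_r}|\nabla v_\pm|^2\dd y=o(r^{n-1}).
\]
If $x\in\partial\Omega$, then $v_-=0$.

Since $(\Sigma_k)$ cuts $\Sigma$, there are $\epsilon(r)\to0$ and, for large $k$, sets $A_k\subset B_r$ with
\[
\Hn\big((\partial^*A_k\cap B_r)\setminus\Sigma_k\big)\le\epsilon(r)r^{n-1},\qquad |(A_k\triangle \mathcal M^+)\cap B_r|\le\epsilon(r)r^n .
\]
Choose $\rho_k\in((1-\sqrt{\epsilon(r)})r,r)$ such that $\Hn((A_k\triangle \mathcal M^+)\cap\partial B_{\rho_k})\le\sqrt{\epsilon(r)}\,r^{n-1}$, and replace $A_k$ by $\mathcal M^+$ in $B_r\setminus B_{\rho_k}$. This adds a boundary of area $o(r^{n-1})$.

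If $x\in\partial\Omega$, we also remove from $A_k$ the set $Q=A_k\setminus\Omega\Subset B_r$. The divergence theorem, for a constant field in the direction of the graph, gives
\[
\Hn(\partial^*Q\cap\partial\Omega)\le C\,\Hn(\partial^*Q\setminus\overline\Omega).
\]
The right-hand side is $o(r^{n-1})$, because $\Sigma_k\subset\overline\Omega$. So this removal also adds a boundary of area $o(r^{n-1})$.

Define $v_k=v_+$ on $A_k$ and $v_k=v_-$ on $B_r\setminus A_k$. This function equals $v$ near $\partial B_r$, vanishes outside $\Omega$, and satisfies
\begin{equation}\label{local}
\limsup_k\Big(\int_{B_r}|\nabla v_k-\nabla v|^2\dd y+\Hn\big((J_{v_k}\cap B_r)\setminus\Sigma_k\big)\Big)=o(r^{n-1}).
\end{equation}

\smallskip\noindent\emph{Step 3: covering.} Let $\eta'>0$. By the Vitali theorem, there are finitely many disjoint closed balls $B$ that cover $\Sigma'$ up to measure $\eta'$, and in each of which the left-hand side of \eqref{local} is at most $\eta'\Hn(\Sigma'\cap B)$. Define $v_k$ as above in these balls, and $v_k=v$ elsewhere. For small $\eta'$ the assertion follows.
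\end{proof}

\begin{corollary}\label{MR}
Let $X_k=(K_k,\Gamma_k)$ and $X=(K,\Gamma)$ be states. If $t_k\to t$, $\sfh(K_k,K)\to0$, and $\Gamma_k\rightsquigarrow\Gamma$, then $\limsup_k\YY(t_k,X_k)\le\YY(t,X)$.
\end{corollary}

\begin{proof}
Since $\partial_t\E$ is bounded, we may take $t_k=t$. Let $X'\succeq X$, and let $u$ be a minimizer for $\E(t,\Gamma')$. Apply Proposition \ref{transfer} to $v=u-g(t)$, with $\Sigma_k=\Gamma_k\cup\dN$ and $\Sigma=\Gamma\cup\dN$. Put $\Gamma_k'=\Gamma_k\cup(J_{v_k}\setminus\dN)$. Then $g(t)+v_k\in\V(g(t),\Gamma_k')$, and $\Gamma'_k\setminus\Gamma_k$ is contained in $\Gamma'\setminus\Gamma$ up to a set of measure $\eta+o(1)$.

Test $\YY(t,X_k)$ with $(\overline\Omega,\Gamma_k')$. The function $\psi$ is monotone and continuous, and $d_{K_k}\to d_K$ uniformly. Letting $k\to\infty$ and then $\eta\to0$ gives the bound $\E(t,X')+\sfD(X,X')$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{energetic}}
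Let $S\subset\R$ be compact, and let $D\subset S$ be a dense set that contains $\min S$, $\max S$, and the endpoints of all gaps. For every $\eta>0$, any two points of $D$ are joined by an \emph{$\eta$-chain}. By this we mean a finite increasing sequence in $D$ each of whose links is a gap or has length at most $\eta$.

\begin{lemma}\label{chain}
If $X_-\preceq X_+$, then $\E(t,X_-)-\E(t,X_+)\le\sfd(X_-,X_+)+\sfc(t,X_-,X_+)$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be a transition. By the definition of $\RR$, for $s<s'$ we have
\begin{equation}\label{link}
\E(t,\vartheta(s))-\E(t,\vartheta(s'))\le\sfd(\vartheta(s),\vartheta(s'))+\delta(\vartheta(s),\vartheta(s'))+\RR(t,\vartheta(s)).
\end{equation}
Sum this along an $\eta$-chain. The terms $\sfd$ add up to $\sfd(X_-,X_+)$. By \eqref{higher} and the uniform continuity of $\vartheta$, the terms $\delta$ of the short links have a sum that vanishes with $\eta$. The remaining terms are bounded by $\Trc(t,\vartheta,S)$.
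\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We omit the index $k$ from the nodes $t^i$, the states $X^i$, and the quantities built from them. Constants are independent of $k$.

\step{Step 1: discrete estimates.}
The operators $\Pi^i=P_{\Gamma^i}-P_{\Gamma^{i-1}}$ are mutually orthogonal projections. The energy released at step $i$ is
\[
F^i:=\E(t^i,X^{i-1})-\E(t^i,X^i)=\tfrac12\|\Pi^iG(t^i)\|^2=\sfD(X^{i-1},X^i)+\RR(t^i,X^{i-1}),
\]
and summation gives
\begin{equation}\label{discrete}
\E(t^j,X^j)+\sum_{i\le j}F^i=\E(0,X_0)+\sum_{i\le j}\int_{t^{i-1}}^{t^i}\partial_t\E(r,X^{i-1})\dd r .
\end{equation}
Hence the strictly increasing parameters
\[
s^j=t^j+\sum_{i\le j}F^i+\int_\Omega(d_{K_0}-d_{K^j})\dd x
\]
are uniformly bounded.

Let $j\le l$ and $t\in[t^j,t^l]$. By the Minkowski and Bessel inequalities,
\[
\Big(\sum_{j<i\le l}\|\Pi^i(G(t^i)-G(t))\|^2\Big)^{1/2}\le\int_{t^j}^{t^l}\|\dot G(r)\|\dd r\le C(s^l-s^j).
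\]
We also have $\E(t,X^j)-\E(t,X^l)=\frac12\sum_{j<i\le l}\|\Pi^iG(t)\|^2$ and $\sum_{j<i\le l}F^i\le s^l-s^j$. Therefore
\begin{equation}\label{E1}
\Big|\E(t,X^j)-\E(t,X^l)-\sum_{j<i\le l}F^i\Big|\le C(s^l-s^j)^{3/2}.
\end{equation}
Apply this with $j+1$ in place of $j$, and use $F^i\ge\sfd(X^{i-1},X^i)$. For $j<l$ we get
\begin{equation}\label{E2}
\begin{aligned}
\YY(t^{j+1},X^j)&=\E(t^{j+1},X^{j+1})+\sfD(X^j,X^{j+1})\\
&\ge\E(t^{j+1},X^l)+\sfd(X^j,X^l)-C(s^l-s^j)^{3/2}.
\end{aligned}
\end{equation}

\step{Step 2: the parametrized limit curve.}
Along a subsequence, the sets $\{s^j\}_j$ converge in the Hausdorff distance to a compact set $S$ with $\min S=0$. An \emph{approximation} of $s\in S$ is a choice of indices $j=j_k$ such that $s^j\to s$.

The quantities $t^j$, $\sum_{i\le j}F^i$, $\Hn(\Gamma^j)$, and $\E(t^j,X^j)$ are uniformly Lipschitz functions of $s^j$. The sets $K^j$ are equicontinuous in $s^j$, because the $L^1$ and uniform topologies coincide on the compact family of the functions $d_K$. By the Arzel\`a--Ascoli theorem we may assume that, for every approximation of every $s\in S$,
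\begin{gather*}
t^j\to\sft(s),\qquad \sum_{i\le j}F^i\to f(s),\qquad \Hn(\Gamma^j)\to m(s),\\
\E(t^j,X^j)\to E(s),\qquad \sfh(K^j,K(s))\to0,
\end{gather*}
with continuous limits. Note that $0\le m(s')-m(s)\le s'-s$ for $s\le s'$.

Fix a countable set $D\subset S$ as above. For each $r\in D$ fix an approximation, and denote its cracks by $\Gamma_k[r]$. For $q,r\in D$, apply Proposition \ref{jumpcut} to the minimizers for $\E(\sft(q),\Gamma_k[r])$. A diagonal argument gives one subsequence and cracks $\Gamma_{q,r}$ with $\Gamma_k[r]\rightsquigarrow\Gamma_{q,r}$. Define
\[
\widehat\Gamma(s)=\Gamma_0\cup\bigcup\{\Gamma_{q,r}:\ q,r\in D,\ r\le s\},\qquad \vartheta(s)=(K(s),\widehat\Gamma(s)).
\]
If $r\le s$, then $\Hn(\Gamma_k[r]\setminus\Gamma^j)\to0$ for every approximation of $s$. Lemma \ref{lsc} thus gives
\begin{equation}\label{cutlim}
\Gamma^j\rightsquigarrow\widehat\Gamma(s),\qquad \Hn(\widehat\Gamma(s))\le m(s).
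\end{equation}
With $\phi=d_{K(s)}$ it also gives $\widehat\Gamma(s)\subset K(s)$. So $\vartheta$ is an increasing curve of states, $\vartheta(0)=X_0$, and Corollary \ref{MR} applies to every approximation. By construction,
\begin{equation}\label{Elsc}
\E(\sft(q),\vartheta(r))\le\liminf\nolimits_k\E(\sft(q),\Gamma_k[r])\qquad\text{for all }q,r\in D .
\end{equation}

\step{Step 3: no area is lost.}
Let $s<s'$ belong to $D$, and put
\[
t=\sft(s),\qquad \ell=m(s')-m(s),\qquad \bar\ell=\sfd(\vartheta(s),\vartheta(s')).
\]
By \eqref{E2}, \eqref{Elsc}, and Corollary \ref{MR},
\[
\E(t,\vartheta(s'))+\ell-C(s'-s)^{3/2}\le\YY(t,\vartheta(s))\le\E(t,\vartheta(s'))+\bar\ell+\delta(\vartheta(s),\vartheta(s')).
\]
If $\bar\ell<\ell$, then $\bar\ell\le s'-s$, and the last term is $o(s'-s)$ by \eqref{higher} and the uniform continuity of $K(\cdot)$. In every case, therefore,
\begin{equation}\label{short}
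\ell\le\bar\ell+o(s'-s),\qquad\text{uniformly as }s'-s\to0 .
\end{equation}

Suppose now that $(s,s')$ is a gap. Then there are consecutive indices with $s^j\to s$ and $s^{j+1}\to s'$. In particular $\sft(s')=t$. Lemma \ref{lsc} gives $\liminf_k\Delta(X^j,X^{j+1})\ge\Delta(\vartheta(s),\vartheta(s'))=:\bar\Delta$. The equality in \eqref{E2} and Corollary \ref{MR} yield
\begin{equation}\label{gap}
E(s')+\ell+\psi(\ell)+\kappa\bar\Delta\le\YY(t,\vartheta(s))\le\E(t,\vartheta(s'))+\bar\ell+\psi(\bar\ell)+\kappa\bar\Delta .
\end{equation}
Since $\E(t,\vartheta(s'))\le E(s')$ by \eqref{Elsc}, and $\psi$ is nondecreasing, we get $\ell\le\bar\ell$.

Sum this inequality and \eqref{short} along an $\eta$-chain from $0$ to $s\in D$, and let $\eta\to0$. We find $m(s)\le\Hn(\widehat\Gamma(s))$. The same holds for every $s\in S\setminus D$, since such a point is a limit from the left of points of $D$. In view of \eqref{cutlim},
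\begin{equation}\label{area}
\Hn(\widehat\Gamma(s))=m(s)\qquad\text{for all }s\in S .
\end{equation}
Hence $\vartheta$ is continuous. By Lemma \ref{lsc}, applied to $\phi$ and to $\max\phi-\phi$, we have $\Hn\res\Gamma^j\overset*\rightharpoonup\Hn\res\widehat\Gamma(s)$ for every approximation of $s$. Moreover $\ell=\bar\ell$, so equality holds in \eqref{gap}. For every gap $(s,s')$, this means that
\begin{equation}\label{gapmin}
E(s')=\E(t,\vartheta(s')),\qquad \vartheta(s')\in M(t,\vartheta(s)).
\end{equation}

\step{Step 4: stability and convergence of the strains.}
Let $s\in S$ and $t=\sft(s)$, and take any approximation of $s$. Apply Proposition \ref{jumpcut} to the minimizers for $\E(t,\Gamma^j)$, along an arbitrary subsequence. It gives a displacement $u$ and a crack $\Gamma$ with $\Gamma^j\rightsquigarrow\Gamma\cup\widehat\Gamma(s)$. By Lemma \ref{lsc} and \eqref{area}, $\Gamma\subset\widehat\Gamma(s)$. Therefore
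\begin{equation}\label{sandwich}
\E(t,\vartheta(s))\le\tfrac12\|e(u)\|^2\le E(s).
\end{equation}
Equality holds if $s=0$, and by \eqref{gapmin} it holds if $s$ is the right endpoint of a gap.

Every other point is non-isolated. If $s$ is any non-isolated point, there are consecutive indices with $s^j\to s$ and $s^{j+1}\to s$. As $\E(t^{j+1},X^{j+1})\le\YY(t^{j+1},X^j)$, Corollary \ref{MR} gives
\[
E(s)\le\YY(t,\vartheta(s))\le\E(t,\vartheta(s)).
\]
So equality holds in \eqref{sandwich} for all $s$, and
\begin{equation}\label{stable}
\RR(\sft(s),\vartheta(s))=0\qquad\text{if $s$ is not isolated in }S .
\end{equation}
In particular $u$ is a minimizer. By the last part of Proposition \ref{jumpcut}, $\sfe(t,\Gamma^j)\to\sfe(t,\widehat\Gamma(s))$ in $L^2$ for every approximation of $s$.

\step{Step 5: the extra dissipation is concentrated on the gaps.}
The function $b=f-m+m(0)$ is nondecreasing, because $F^i\ge\sfd(X^{i-1},X^i)$. By \eqref{discrete}, $E+f$ is constant on each set $S_t=\{s\in S:\sft(s)=t\}$. So for $s\le s'$ in $S_t$,
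\begin{equation}\label{bjump}
b(s')-b(s)=\E(t,\vartheta(s))-\E(t,\vartheta(s'))-\sfd(\vartheta(s),\vartheta(s')).
\end{equation}
If $(s,s')$ is a gap, \eqref{gapmin} turns this into
\begin{equation}\label{bgap}
b(s')-b(s)=\delta(\vartheta(s),\vartheta(s'))+\RR(t,\vartheta(s)).
\end{equation}

For arbitrary $s<s'$ in $D$, with $t=\sft(s)$, we get from \eqref{E1} and \eqref{Elsc} that
\[
f(s')-f(s)\le\E(t,\vartheta(s))-\E(t,\vartheta(s'))+C(s'-s)^{3/2}.
\]
By \eqref{link} and \eqref{higher}, it follows that $b(s')-b(s)\le\RR(t,\vartheta(s))+o(s'-s)$. If this residual is not zero, then $s$ is isolated by \eqref{stable}. In that case $s$ is the left endpoint of a gap contained in $(s,s')$, and by \eqref{bgap} the residual is at most the increment of $b$ over that gap.

Summing along $\eta$-chains, we see that $b(\max S)$ does not exceed the sum of the increments of $b$ over all gaps. Since $b$ is monotone, its increment between any two points of $S$ equals the sum of its increments over the gaps in between. By \eqref{stable} and \eqref{bgap}, for $s\le s'$ in $S_t$ this increment is the cost of $\vartheta$ on $S\cap[s,s']$. Comparing \eqref{bjump} with Lemma \ref{chain}, we conclude that
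\begin{equation}\label{optimal}
b(s')-b(s)=\Trc(t,\vartheta,S\cap[s,s'])=\sfc(t,\vartheta(s),\vartheta(s')).
\end{equation}

\step{Step 6: conclusion.}
Let $\sfs_k(0)=0$, and $\sfs_k(t)=s^i$ for $t\in(t^{i-1},t^i]$. By Helly's theorem we may assume that $\sfs_k(t)\to\sfs(t)\in S$ for every $t$. Then $\sft(\sfs(t))=t$ and $S_t=S\cap[\sfs(t-),\sfs(t+)]$, with the conventions $\sfs(0-)=0$ and $\sfs(T+)=\sfs(T)=\max S$.

Define $X(t)=\vartheta(\sfs(t))$. By continuity, $X(t\pm)=\vartheta(\sfs(t\pm))$. Statement (a) follows from Steps 2--4. Statement (b) holds for the restriction of $\vartheta$ to $S_t$, by \eqref{gapmin}, \eqref{stable}, \eqref{bjump}, and \eqref{optimal}.

The points $\sfs(t-)$ for $t>0$, and the point $\sfs(0+)$, are not isolated in $S$. By \eqref{stable}, $X(t)$ is stable for every $t\notin\mathrm J_X$.

If $r$ is a continuity point of $\sfs$ and $r\in(t^{i-1},t^i]$, then $s^{i-1}\to\sfs(r)$. So $\partial_t\E(r,X^{i-1})\to\partial_t\E(r,X(r))$ by Step 4 and \eqref{power}. Dominated convergence in \eqref{discrete} gives
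\[
\E(t,X(t))+\Hn(\Gamma(t)\setminus\Gamma_0)+b(\sfs(t))=\E(0,X_0)+\int_0^t\partial_t\E(r,X(r))\dd r .
\]
Each gap has both endpoints in a single set $S_r$. Hence $b(\sfs(t))=\Jmp_\sfc(X;[0,t])$ by Step 5, and \eqref{EB} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{energetic}]
Take $\psi=0$, $\kappa=0$, and $K_0=\overline\Omega$. Each $X^j$ is stable at time $t^j$: for $j=0$ by assumption, and for $j\ge1$ because $\sfd$ is additive along increasing chains. Corollary \ref{MR} gives $E(s)\le\YY(\sft(s),\vartheta(s))$, so $\vartheta(s)$ is stable for every $s\in S$. This proves (S). By \eqref{bgap} and Step 5 we have $b\equiv0$, so \eqref{EB} reduces to (E).
\end{proof}

\section{Compact cracks in the plane}\label{s6}

We combine Theorem \ref{ahl} with an induction on the time steps. This way of obtaining a density bound independent of the time step is due to \cite{BG}, for antiplane quasistatic evolutions.

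\begin{proof}[Proof of Theorem \ref{plane}]
\emph{Step 1: quasiminimality away from the old crack.} Let $u$ be a minimizer for $\E(t^i,\Gamma^i)$, and let $O=\Omega\setminus K^{i-1}$. Then $\Gamma^i\cap O=J_u\cap O$, since otherwise removing the unused part of $\Gamma^i$ would decrease $\sfD$. Also
\[
\E(t^i,X^i)+\sfD(X^{i-1},X^i)\le C_0:=\tfrac12\max\nolimits_t\|G(t)\|^2 .
\]
Let $B\Subset O$ be a ball and $\{v\ne u\}\Subset B$. We claim that \eqref{qm} holds with
\[
M=1+\operatorname{Lip}(\psi;[0,2C_0])+\kappa\operatorname{diam}\Omega .
\]
This is trivial if $\Hu(J_v\cap B)>C_0$. Otherwise it follows by comparing $\Gamma^i$ with $(\Gamma^i\setminus B)\cup(J_v\cap B)$ in \eqref{scheme}. Theorem \ref{ahl} now gives a constant $c>0$, independent of $i$ and of the partition, such that
\begin{equation}\label{new}
\Hu(\Gamma^i\cap B_\rho(x))\ge c\rho\qquad\text{if }x\in K^i\text{ and }B_\rho(x)\subset\Omega\setminus K^{i-1}.
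\end{equation}

In the scalar case we first reduce to $SBV$. The function $u$ is bounded on almost every circle around $x$. Truncating it inside such a circle gives another minimizer, which is bounded there. We apply \cite{BL} to this minimizer. No restriction on $\rho$ is needed, because \eqref{qm} is invariant under scaling.

\smallskip\noindent\emph{Step 2: induction.} We show that every $X^i$ satisfies \eqref{ldb} with the constant in \eqref{new}. For $i=0$ there is nothing to prove. Let $x\in K^i$ and $B_r(x)\subset\Omega\setminus K_0$. If $B_r(x)$ does not meet $K^{i-1}$, we use \eqref{new}.

Otherwise let $y\in K^{i-1}$ be a point nearest to $x$, and let $d=|x-y|<r$. Then $B_{r-d}(y)\subset B_r(x)$, and the sets $\Gamma^i\cap B_d(x)$ and $\Gamma^{i-1}\cap B_{r-d}(y)$ are disjoint. By \eqref{new} and the induction hypothesis,
\[
\Hu(\Gamma^i\cap B_r(x))\ge c\,d+c\,(r-d)=c\,r .
\]

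\smallskip\noindent\emph{Step 3: passage to the limit.} Each state $(K,\Gamma)=\vartheta(s)$ is a limit of discrete states, with $\sfh(K^j,K)\to0$ and $\Hu\res\Gamma^j\overset*\rightharpoonup\Hu\res\Gamma$. Applying \eqref{ldb} on slightly smaller balls, centred at points of $K^j$ that tend to $x$, gives \eqref{ldb} for $(K,\Gamma)$.

The set $\Gamma$ has density zero at $\Hu$-a.e.\ point of its complement. So \eqref{ldb} implies $\Hu\big((K\cap\Omega)\setminus(K_0\cup\Gamma)\big)=0$. The last assertion follows, since $K_0\cap\Omega\subset\Gamma$ and $\Hu(\partial\Omega)<\infty$.
\end{proof}

Step 2 is where $n=2$ is needed. In higher dimension it gives only the lower bound $c\,d^{\,n-1}+c\,(r-d)^{n-1}$, which is less than $c\,r^{n-1}$ for $0<d<r$.

\end{document}
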